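\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,latexsym}
\newcommand\RR{{\mathbb R}}
\newcommand\CC{{\mathbb C}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\ZZ{{\mathbb Z}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sym}{Sym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Defn}[thm]{Definition}
\newtheorem{Ex}[thm]{Example}
\newtheorem{Rems}[thm]{Remarks}
\newenvironment{defn}{\begin{Defn}\rm}{\hfill$\Box$\end{Defn}}
\newenvironment{ex}{\begin{Ex}\rm}{\hfill$\Box$\end{Ex}}
\newenvironment{rems}{\begin{Rems}\rm}{\hfill$\Box$\end{Rems}}
\newenvironment{prf}{\noindent{\bf Proof.}}{\hfill$\Box$\medskip}

\begin{document}
\title{Very ample polarisations of arbitrary type\\ on general abelian varieties}
\author{Claude}
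\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to an error of lower order, which types of polarisation are very ample on a general complex abelian variety of dimension $g$. The deciding quantity is the number $\nu$ of independent odd theta functions. Apart from one explicit family of types, which is settled separately, the condition $\nu\ge g+g^{3/4}$ is sufficient for large $g$, whereas $\nu>g$ is necessary. Earlier sufficient conditions required exponentially many sections. The proof uses totally degenerate abelian varieties built from random lattices, and bounds for Gram matrices of nearly orthogonal vectors. Two families of examples conclude the paper.
\end{abstract}

\section{Introduction}

We begin by fixing terminology. A {\bf type} is a sequence $D=(d_1,\ldots,d_g)$ of positive integers with $d_1|d_2|\cdots|d_g$. Exponents indicate repeated entries, and may be zero. We put
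\[ G=\bigoplus_{i=1}^g\ZZ/d_i\ZZ~,\qquad \chi=|G|=d_1\cdots d_g~,\qquad \nu=\frac{\chi-2^{\sigma}}{2}~, \]
where $\sigma$ is the number of even $d_i$. An ample line bundle $L$ on a $g$-dimensional abelian variety $A$ has type $D$ if the group of translations preserving $L$ is isomorphic to $G\times G$. Then $h^0(A,L)=\chi$, and a suitable symmetric translate of $L$ has exactly $\nu$ independent odd sections.

The subject of this paper is the question when the sections of $L$ embed a general $A$ in projective space. The moduli space for a given type is irreducible \cite[Chapter 8]{BL} and very ampleness is an open condition, so the answer is a property of $D$.

\begin{defn}
The type $D$ is {\bf very ample} if some complex abelian variety carries a very ample line bundle of type $D$. Equivalently, $L$ is very ample for a general pair $(A,L)$ of type $D$.
\end{defn}

The classical results concern powers of line bundles.

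\begin{ex} {\bf (Lefschetz, Ohbuchi)}
Every type with $d_1\ge3$ is very ample. The square of an ample line bundle without fixed divisor is very ample. Hence so is every type with $d_1=2$ other than $(2^g)$. See \cite{Oh} and \cite[Chapter 4]{BL}.
\end{ex}

This leaves the types with $d_1=1$. We shall see that, with one family of exceptions, the transition to very ampleness takes place at $\nu=g+o(g)$, whatever the structure of $G$.

The following standard facts will be used. The second inequality in (a) is the Welch bound.

\begin{prop}\label{prop:basic}
Let $H$ be the Gram matrix of $m$ real unit vectors spanning a space of dimension $d$, and let $F=\sum_{i\ne j}H_{ij}^2$.
\begin{enumerate}
\item[(a)] We have $m-d\le F$, $m^2/d\le m+F$ and $\|H-I\|\le\sqrt F$.
\item[(b)] If $\det H\ge0.99$, then $F\le1/25$.
\end{enumerate}
\end{prop}

\begin{prf}
The eigenvalues of $H$ satisfy $\sum\lambda_i=m$ and $\sum(\lambda_i-1)^2=F$, which gives (a). In (b) we have $\sum(\lambda_i-1-\log\lambda_i)=-\log\det H<0.011$. This forces $\lambda_i\le3/2$, and in this range $\lambda-1-\log\lambda\ge(\lambda-1)^2/3$.
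\end{prf}

The paper is arranged as follows. Section 2 expresses the failure of very ampleness as a system of equations between theta series over a valued field. Section 3 states the results. In Sections 4 and 5 we construct a lattice whose points near any given centre have almost linearly independent tensor squares. Sections 6 and 7 show that each independent theta equation forces a difference of two squared lengths into the value group of the field generated by the unknowns. This group has rank at most $2g+1$, which yields the main theorem. Section 8 contains examples, and the appendix an auxiliary choice in the group $G$.

For surfaces the problem was solved by Ramanan \cite{Ra}. The closest work in higher dimension is that of Debarre, Hulek and Spandaw \cite{DHS}. They proved by degeneration that $(1^{g-1},d)$ is very ample for $d>2^g$. They conjectured that $d\ge2g+2$ suffices, and pointed out that the behaviour of the linear system probably depends on the type. Iyer \cite{Iy1} showed that $d=2g+2$ fails for $g\ge3$, because of the involution $-1$. For arbitrary types, sufficient conditions were given by Bauer \cite{Ba}, Iyer \cite{Iy2}, Hwang and To \cite{HT}, and Ito \cite{It}. The best of these in terms of $\chi$ alone is Ito's: a general polarisation with $\chi>2^{2g-1}$ is projectively normal, hence very ample. To our knowledge, no subexponential bound has appeared in the literature.

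Testing very ampleness on a degeneration is the method of \cite{DHS}. Embeddings of skeleta by tropical theta functions are studied in \cite{KY}. Our lattice construction combines the mean value theorem of Siegel and Rogers, Rogers' method of completing a partial covering \cite{Ro2} (see also \cite{ORW}), and the concentration argument of Gromov and Milman \cite{GM}.

\section{Theta series and totally degenerate abelian varieties}

Let $K=\CC((t^{\RR}))$ be the field of Hahn series, with valuation $\val(t^a)=a$. It is complete and algebraically closed, and $\val$ is trivial on $\CC$. Since $K$ has the cardinality of the continuum, it is isomorphic to $\CC$ as an abstract field. Thus $D$ is very ample as soon as there is a very ample line bundle of type $D$ over $K$.

We shall use {\bf Abhyankar's inequality} \cite{Ab}: if $\CC\subset k\subset K$ is a field of transcendence degree $\tau$ over $\CC$, then $\val(k^*)$ spans a $\QQ$-vector space of dimension at most $\tau$.

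Let $\Lambda_0\subset\Lambda$ be lattices in Euclidean $\RR^g$ with $\Lambda/\Lambda_0=G$. Elements $r\in G$ are regarded as subsets of $\Lambda$ and called {\bf classes}. Embed $\Lambda$ in the torus $T={\rm Hom}(\Lambda,K^*)$ by sending $\lambda$ to $n\mapsto t^{2\langle\lambda,n\rangle}$. The next statement is the totally degenerate case of non-archimedean uniformisation; see \cite{BoLu}, and \cite{FRSS,KY} for expositions.

\begin{thm}\label{thm:unif}
The analytic quotient $T/\Lambda_0$ is an abelian variety $A$. It carries an ample line bundle $L$ for which the series
\[ \theta_r(u)=\sum_{n\in r}t^{|n|^2}u(n)\qquad(r\in G,\ u\in T) \]
form a basis of $H^0(A,L)$.
\end{thm}

Translation by $\lambda\in\Lambda$ permutes the $\theta_r$ up to a common factor. Translation by a character $\rho$ of $G$ multiplies $\theta_r$ by $\rho(r)$. These $\chi^2$ translations are all those preserving $L$, so $L$ has type $D$.

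\begin{prop}\label{prop:fail}
If $L$ is not very ample, then one of the following holds.
\begin{enumerate}
\item[(I)] There are $u,u'\in T$ with different images in $A$, and $c\in K^*$, such that $\theta_r(u)=c\,\theta_r(u')$ for all $r\in G$.
\item[(II)] There are $u\in T$ and a nonzero affine function $f:\Lambda\to K$ such that $\sum_{n\in r}t^{|n|^2}u(n)f(n)=0$ for all $r\in G$.
\end{enumerate}
\end{prop}

\begin{prf}
A base point gives (II) with $f=1$. In the absence of base points, two points which are not separated give (I). A tangent vector which is not separated gives (II), since an invariant vector field on $T$ multiplies $u(n)$ by a linear function of $n$.
\end{prf}

\section{Main results}

\begin{thm}\label{thm:main}
There is an absolute constant $g_0$ with the following property. Let $g\ge g_0$, and let $D=(d_1,\ldots,d_g)$ be a type which is not of the form $(1^a,2^b,4)$. If
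\[ \nu\ge g+g^{3/4}~, \]
then $D$ is very ample.
\end{thm}

Both the leading term and the exception are forced.

\begin{prop}\label{prop:nec}
\begin{enumerate}
\item[(i)] If $\nu<g$, or if $\nu=g\ge5$, then $D$ is not very ample.
\item[(ii)] The type $(1^a,2^b,4)$ is very ample iff $a=0$.
\end{enumerate}
\end{prop}

In terms of the number of sections alone we obtain a complete classification above a linear bound.

\begin{cor}\label{cor:lin}
There is an absolute constant $C$ such that a type with $\chi\ge Cg$ fails to be very ample iff it equals $(1^a,2^b)$, or $(1^a,2^b,4)$ with $a\ge1$. For sufficiently large $g$ any fixed $C>3$ will do, but $C=3$ will not.
\end{cor}

\begin{rems}
\begin{enumerate}
\item If all $d_i$ are odd, or more generally if $2^\sigma=o(g)$, the threshold is $\chi=2g+o(g)$. This is the value suggested by counting dimensions.
\item The range $g<\nu<g+g^{3/4}$ is not decided by these results. We have not computed $g_0$, and the proof would give a large value.
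\end{enumerate}
\end{rems}

The proofs are completed in Section \ref{sec:proofs}. In the work towards Theorem \ref{thm:main}, $g$ is sufficiently large, and all constants, including those in $O(\cdot)$, are absolute. We put
\[ \delta=g^{-1/2}\log g~,\qquad N_0=g+g^{3/4}~. \]

\section{Random lattices}

We write $\vol(v_1,\ldots,v_k)$ for the $k$-dimensional volume of the parallelepiped spanned by the $v_i$, and $\Lambda_\QQ$ for the rational span of $\Lambda$.

\begin{prop}\label{prop:lattice}
Let $S\subset G$ have at most $g^6$ elements. There are lattices $\Lambda_0\subset\Lambda\subset\RR^g$ with $\Lambda/\Lambda_0=G$ and the following properties.
\begin{enumerate}
\item[(L1)] The $\QQ$-linear map $\Sym^2\Lambda_\QQ\to\RR$ given by $v\otimes v\mapsto|v|^2$ is injective.
\item[(L2)] Let $k\le\sqrt g$, and let $v_1,\ldots,v_k\in\Lambda$ be linearly independent vectors of length at most $3$. If the class of each is a signed sum of at most eight elements of $S$, then $\vol(v_1,\ldots,v_k)\ge(1-3\delta)^k$.
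\item[(L3)] From a translate of $\Lambda_0$ remove one coset of a proper subgroup of $\Lambda_0$, and at most $28$ affine hyperplanes. The remainder meets every ball of radius $1+C_0\delta$, where $C_0$ is an absolute constant.
\end{enumerate}
\end{prop}

Two lemmata prepare the proof of (L3). The dual of a lattice $\Gamma$ is denoted by $\Gamma^*$.

\begin{lemma}\label{lem:conc}
Suppose that all nonzero vectors of $\Gamma^*$ have length at least $\mu$. Let $H$ be a proper subgroup of $\Gamma$, and let $a,b>0$. Consider the points $x$ with $\dist(x,\Gamma)\le a$ for which all points of $\Gamma$ within distance $a+2b$ of $x$ lie in one coset of $H$. They form a set of density at most $5^{1-\mu b}$.
\end{lemma}

\begin{prf}
Choose $\xi\notin\Gamma^*$ with $\langle\xi,H\rangle\subset\ZZ$. If $\dist(\xi,\Gamma^*)=d<\mu/3$, then $\dist(2\xi,\Gamma^*)\ge\min(2d,\mu-2d)$. After repeated doubling we may therefore assume $\dist(\xi,\Gamma^*)\ge\mu/3$.

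Let $Z$ be the set of points having nearest lattice points in two different cosets of $H$. It is closed, nonempty and $\Gamma$-periodic. For $x\notin Z$ put $e(x)=\exp(2\pi i\langle\xi,n\rangle)$, where $n$ is a nearest lattice point. This function is locally constant. If $\varphi$ is Lipschitz, $\Gamma$-periodic and zero on $Z$, then $\varphi e$ is Lipschitz and has its frequencies in $\xi+\Gamma^*$. Parseval's formula on $\RR^g/\Gamma$ gives
\[ \int|\nabla\varphi|^2=\int|\nabla(\varphi e)|^2\ge4\mu^2\int|\varphi|^2~. \]
Let $m_j$ be the density of $\{x:\mu\dist(x,Z)>j\}$. The choice $\varphi=\min(1,(\mu\dist(\cdot,Z)-j)_+)$ yields $m_j-m_{j+1}\ge4m_{j+1}$. Hence $m_j\le5^{-j}$.

Finally, if $\dist(x,\Gamma)\le a$ and $\dist(x,Z)\le b$, then two cosets of $H$ come within distance $a+2b$ of $x$.
\end{prf}

Fix a prime $q$ with $g\le q\le2g$. We call a periodic set, or a subset of a finite group, {\bf thin} if its density is at most $e^{-c\delta g}$ for some absolute $c>0$.

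\begin{lemma}\label{lem:complete}
Let $g^{O(g)}$ thin subsets of $q^{-1}\Gamma/\Gamma$ be given. Let $s=\lceil C\sqrt g\rceil$ with a sufficiently large constant $C$. With probability $1-o(1)$, none of these sets contains a coset of the subgroup generated by $s$ independent uniform elements $a_1,\ldots,a_s$.
\end{lemma}

\begin{prf}
Let $B_0$ be one of the sets, put $B_i=B_{i-1}\cap(B_{i-1}-a_i)$, and let $\beta_i$ be the density of $B_i$. The conditional expectation of $\beta_i$ is $\beta_{i-1}^2$. Hence $\beta_i>\beta_{i-1}^{3/2}$ has conditional probability at most $e^{-c\delta g/2}$.

After $O(\log g)$ steps with $\beta_i\le\beta_{i-1}^{3/2}$ the density is below $q^{-g}$, and thus zero. So $B_s\ne\emptyset$ requires at least $s/2$ steps of the other kind. This has probability at most $2^sg^{-cs\sqrt g/4}$. If $C$ is large, the sum of these probabilities over all the sets is $o(1)$. A coset contained in $B_0$ would be contained in $B_s$.
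\end{prf}

\noindent{\bf Proof of Proposition \ref{prop:lattice}.}
Let $R$ be the radius of the ball of volume one, so that $R$ is of order $\sqrt g$. We construct $\Lambda_0$ with covolume one, and divide all lengths by $R$ at the end.

The mean value theorem \cite{Si,Ro1,MR} says that for a Haar random unimodular lattice and $k<g$, the expected number of linearly independent $k$-tuples of lattice vectors in a Borel subset of $(\RR^g)^k$ is the Lebesgue measure of that set. We also use the following observation:
\begin{equation}\label{eq:hyp}
\mbox{a hyperplane meets a translate of $\Gamma$ inside one coset of a sublattice of index $2$.}
\end{equation}

{\bf 1. A lattice which almost covers.} Let $\Gamma_0$ be a Haar random unimodular lattice. With probability at least $1-2^{-g}$, all nonzero vectors of $\Gamma_0^*$ have length at least $R/2$.

Put $V=(1+\delta)^g$. The number of lattice points within distance $(1+\delta)R$ of a uniform point of $\RR^g/\Gamma_0$ has mean $V$, and by the mean value theorem its variance is $V$. It is therefore zero with probability at most $1/V$. So with probability $1-o(1)$, the points at distance greater than $(1+\delta)R$ from $\Gamma_0$ form a thin set.

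Assume that both events occur. The covered set has density above $1/2$, so its sum with itself is $\RR^g$. Thus $\Gamma_0$ has covering radius at most $3R$, and $q^{-1}\Gamma_0$ has covering radius at most $\delta R$.

{\bf 2. Sublattices of index a power of two.} Let $\Gamma'\subset\Gamma_0$ have index $2^j$ with $j\le30$. The nonzero vectors of its dual have length at least $2^{-31}R$. Apply Lemma \ref{lem:conc} with $b=\delta R$ along a chain of sublattices of index two. It follows that for $x$ outside a thin set, every coset of $\Gamma'$ in $\Gamma_0$ comes within distance $(1+61\delta)R$ of $x$.

Let $B(\Gamma')\subset q^{-1}\Gamma_0/\Gamma_0$ consist of the points at which this fails for the radius $(1+62\delta)R$. Their Voronoi cells with respect to $q^{-1}\Gamma_0$ lie in the thin set, so $B(\Gamma')$ is thin. There are $2^{O(g)}$ choices of $\Gamma'$. With probability $1-o(1)$, Lemma \ref{lem:complete} yields a lattice $\Gamma_0\subset\Gamma_1\subset q^{-1}\Gamma_0$ no coset of which lies in any $B(\Gamma')$.

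Then every sublattice $\Gamma_1'\subset\Gamma_1$ of index $2^j$, $j\le30$, has covering radius at most $(1+63\delta)R$. Indeed, put $\Gamma'=\Gamma_1'\cap\Gamma_0$. For $x\in q^{-1}\Gamma_0$ choose $h\in\Gamma_1$ with $x-h\notin B(\Gamma')$. Since $q$ is odd, $\Gamma_0+h$ meets $\Gamma_1'$ in a coset of $\Gamma'$, and this coset comes within distance $(1+62\delta)R$ of $x$.

{\bf 3. Subgroups of prime index.} Let $\Gamma'\subset\Gamma_1$ have index $2^j$ with $j\le29$, and let $H\subset\Gamma'$ have prime index. Let $B(\Gamma',H)\subset q^{-1}\Gamma_1/\Gamma_1$ consist of those $x$ such that, for some coset of $\Gamma'$ in $\Gamma_1$, all its points within distance $(1+66\delta)R$ of $x$ lie in one coset of $H$. By Step 2 and Lemma \ref{lem:conc} this set is thin.

Only $g^{O(g)}$ of these sets are nonempty. To see this, fix $\Gamma'$, a coset of it, and $x$ modulo $\Gamma'$. There are $g^{O(g)}$ ways of doing so. By Step 2 and (\ref{eq:hyp}), the points in question do not lie in a hyperplane. Their differences thus generate a subgroup of index at most $(3Rq)^g$ in $\Gamma'$, and $H$ must contain it. The number of subgroups of prime index in a finite abelian group is at most its order, which proves the claim.

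With probability $1-o(1)$, Lemma \ref{lem:complete} yields $\Gamma_1\subset\Gamma_2\subset q^{-1}\Gamma_1$ no coset of which lies in any $B(\Gamma',H)$. We check that $\Gamma_2$ satisfies (L3) with radius $(1+67\delta)R$.

Enlarge the removed coset to a coset $C$ of a subgroup $H_2\subset\Gamma_2$ of prime index $\ell$. By (\ref{eq:hyp}) there is a coset $X$ of a sublattice $\Gamma_2'\subset\Gamma_2$ of index $2^j$, $j\le29$, which misses the hyperplanes, and which also misses $C$ if $\ell=2$. Every coset of $\Gamma_1$ in $\Gamma_2$ meets $X$ in a coset of $\Gamma'=\Gamma_2'\cap\Gamma_1$. If $\ell=2$ or $\Gamma_1\subset H_2$, one of these cosets misses $C$, and Step 2 applies to it.

Otherwise $H=H_2\cap\Gamma'$ has index $\ell$ in $\Gamma'$. For $x\in q^{-1}\Gamma_1$ choose $h\in\Gamma_2$ with $x-h\notin B(\Gamma',H)$. Within distance $(1+66\delta)R$ of $x$, the set $X\cap(\Gamma_1+h)$ meets two cosets of $H_2$. One of them differs from $C$. This proves the assertion about $\Gamma_2$.

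Rescale $\Gamma_2$ to a unimodular lattice $\Lambda_0$. The scaling factor is $q^{O(\sqrt g)/g}=1+O(\delta)$, so (L3) holds with probability $1-o(1)$. The random choices can be made for every $\Gamma_0$, and they commute with ${\rm SL}_g(\RR)$. Hence $\Lambda_0$ is again Haar distributed.

{\bf 4. Volumes.} Given $\Lambda_0$, choose $\Lambda$ together with an isomorphism $\Lambda/\Lambda_0\simeq G$ uniformly among the finitely many possibilities. Up to scaling, $\Lambda$ is Haar distributed, so (L1) holds almost surely.

Fix $k\le\sqrt g$ and classes $r_1,\ldots,r_k$. The expected counting measure of the linearly independent tuples in $r_1\times\cdots\times r_k$ is ${\rm SL}_g(\RR)$-invariant, hence a multiple of Lebesgue measure. Fatou's lemma, applied to large dilates of an open ball in the space of independent tuples, shows that the factor is at least one. By the mean value theorem for $\Lambda$, the $\chi^k$ factors have sum $\chi^k$. So each of them equals one.

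Put $R_1=(1-3\delta)R$, and let $h_i$ be the distance of $v_i$ from the span of $v_1,\ldots,v_{i-1}$. The indicator function of $\{\vol(v_1,\ldots,v_k)<R_1^k\}$ is at most $\prod_i(R_1/h_i)^{g-k}$. The volumes $\omega_j$ of the unit balls satisfy $\omega_{j-1}\le j\omega_j$ and $\omega_g=R^{-g}$. Therefore
\begin{align*}
\int_{|v_i|\le3R}(R_1/h_i)^{g-k}\,dv_i
&\le(6R)^{i-1}\,g\,\omega_{g-i+1}\,R_1^{g-k}(3R)^{k-i+1}\\
&\le g(6g)^k(1-3\delta)^{g-k}\le g^{-\sqrt g/2}~.
\end{align*}
At most $g^{50}$ classes are admitted in (L2). The probability that (L2) fails is thus at most $\sum_{k\ge1}g^{(50-\sqrt g/2)k}=o(1)$. \hfill$\Box$

\section{Squares of short vectors}

Fix $S$ and lattices as in Proposition \ref{prop:lattice}, and two centres $x,y\in\RR^g$. A {\bf short vector} is a vector $a=n-x$ or $a=n-y$ such that the class of $n\in\Lambda$ lies in $S$ and $|a|\le1+C_0\delta$. The choice of centre is part of the data. A family of short vectors is {\bf separated} if $|a\pm a'|\ge1/10$ for any two of its members and both signs.

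Such a family may have more than $g$ members. Nevertheless its squares are almost independent.

\begin{prop}\label{prop:squares}
Let $a_1,\ldots,a_m$ be a separated family with $m\le6g$, and let $P\subset\RR^g$ be a subspace of dimension at most two. Then the images of the $a_i\otimes a_i$ in $\Sym^2(\RR^g/P)$ span a space of dimension at least $m-O(g^{7/10}\log g)$.
\end{prop}

We first remove a small subspace which accounts for the large correlations. Put $C_1=2C_0+3$, and let $C_1\delta\le\eta\le10^{-4}$. The {\bf lift} of a short vector $a$ is $\widehat a=(a,\sqrt\eta,0)$ or $(a,0,\sqrt\eta)\in\RR^{g+2}$, according to its centre. It has length at most $1+\eta$.

\begin{lemma}\label{lem:orth}
For every separated family there is a subspace $W\subset\RR^{g+2}$ of dimension at most $\eta^{-1}\log\eta^{-1}$ with the following property. If $w_1,\ldots,w_l$ are the normalised projections to $W^\perp$ of the lifts not in $W$, then
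\begin{equation}\label{eq:orth}
\max_{i\ne j}\langle w_i,w_j\rangle^2\le12\eta~,\qquad
\sum_{i\ne j}\langle w_i,w_j\rangle^2\le1+O(\eta^2l^2)~.
\end{equation}
\end{lemma}

\begin{prf}
Any $k\le\sqrt g$ linearly independent lifts span a volume of at least $\eta(1-\eta)^k$. Indeed, for each centre which occurs, subtract one of its lifts from the others. Then (L2) applies to the differences, and each of the at most two remaining lifts contributes a factor of at least $\sqrt\eta$.

Among the linearly independent subfamilies with $0\le k\le\sqrt g$ lifts, choose one minimising $\vol/(1-2\eta)^k$. Let $W$ be its span. Comparison with the empty family gives $\eta(1-\eta)^k\le(1-2\eta)^k$, and so $k\le\eta^{-1}\log\eta^{-1}\le\sqrt g/2$.

Put $J=\lfloor1/(600\eta)\rfloor\le\sqrt g/2$. By minimality, if $j\le J$ lifts are independent modulo $W$, their projections span a volume of at least $(1-2\eta)^j$. The corresponding $w_i$ thus have Gram determinant at least
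\begin{equation}\label{eq:gram}
\Big(\frac{1-2\eta}{1+\eta}\Big)^{2j}\ge1-6\eta j\ge0.99~.
\end{equation}

We claim that any $j\le J$ of the $w_i$ are independent. A lift outside $W$ has a projection of length between $1-2\eta$ and $1+\eta$, so its component in $W$ has length at most $\sqrt{6\eta}$. Two parallel projections would give $|a\pm a'|\le3\eta+2\sqrt{6\eta}<1/10$ for one sign, which is excluded. A minimal dependent subfamily therefore has $j\ge3$ members. Solving for the member with the smallest coefficient, we may write $w_j=\sum_{i<j}c_iw_i$ with all $|c_i|\ge1$. If $j\le J$, then (\ref{eq:gram}) and Proposition \ref{prop:basic} give $1=|w_j|^2\ge\frac45(j-1)$, a contradiction.

The first inequality in (\ref{eq:orth}) is now (\ref{eq:gram}) for $j=2$. By Proposition \ref{prop:basic}(b), the sum in (\ref{eq:orth}) restricted to any subfamily of at most $J$ members is below one. If $l>J$, averaging over the subfamilies of $J$ members gives the second inequality.
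\end{prf}

\begin{lemma}\label{lem:few}
A separated family contained in a subspace of $\RR^g$ of dimension $d$, where $1\le d\le\sqrt g$, has $O(d)$ members.
\end{lemma}

\begin{prf}
Let $M(d)$ be the maximal number of members in dimension at most $d$. For bounded $d$ it is bounded, by separation. For large $d$ apply Lemma \ref{lem:orth} with $\eta=d^{-2/3}$. Then $\dim W\le d/2$, so at most $M(\lfloor d/2\rfloor)$ lifts lie in $W$.

The vectors $w_1,\ldots,w_l$ span a space of dimension at most $d+2$. Proposition \ref{prop:basic}(a) gives $l^2/(d+2)\le l+1+O(d^{-4/3}l^2)$, hence $l\le3d$. Thus $M(d)\le3d+M(\lfloor d/2\rfloor)$, and the lemma follows by induction.
\end{prf}

\noindent{\bf Proof of Proposition \ref{prop:squares}.}
Apply Lemma \ref{lem:orth} with $\eta=C_1\delta$. By Lemma \ref{lem:few}, only $O(\sqrt g)$ lifts lie in $W$. We discard them.

Let $P'$ be the projection of $P\times\RR^2$ to $W^\perp$, and let $\epsilon_i$ be the length of the component of $w_i$ in $P'$. Since $\dim P'\le4$, Proposition \ref{prop:basic}(a) and (\ref{eq:orth}) give $\sum\epsilon_i^2=O(\sqrt g\log g)$. We also discard the $O(g^{7/10}\log g)$ indices with $\epsilon_i^2>g^{-1/5}$.

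For the remaining indices let $w_i'$ be the normalised component of $w_i$ orthogonal to $P'$. Then $|\langle w_i',w_j'\rangle|\le2(|\langle w_i,w_j\rangle|+\epsilon_i\epsilon_j)$, and therefore
\[ \sum_{i\ne j}\langle w_i',w_j'\rangle^4
=O\Big(\eta+\eta^3g^2+\big({\textstyle\sum_i}\epsilon_i^4\big)^2\Big)=O(g^{3/5}\log^2g)~. \]
The left side is the quantity $F$ of Proposition \ref{prop:basic} for the unit vectors $w_i'\otimes w_i'$. It thus bounds the dimension of the space of linear relations between them. Finally, $w_i'$ is a multiple of the image of $a_i$ under a fixed linear map on $\RR^g/P$, namely the orthogonal projection to $(W+(P\times\RR^2))^\perp$. \hfill$\Box$

\section{Reduction to a count of valuations}\label{sec:red}

From now on $D$ satisfies the hypotheses of Theorem \ref{thm:main}. The group $2G$ has order one only for the types $(1^a,2^b)$, where $\nu=0$, and order two only for the types $(1^a,2^b,4)$. Hence $|2G|\ge3$.

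Let $S\subset G$ be the set provided by Lemma \ref{lem:S}, with the properties (S1)--(S4) listed there. For $\chi\le g^6$ it is simply $G$. Choose lattices by Proposition \ref{prop:lattice}, and let $(A,L)$ be given by Theorem \ref{thm:unif}.

Our first aim is to locate the dominant terms of the series which will occur. Let $X=v_0+\Lambda_0\subset\RR^g$. A {\bf unit character} is a character with values in $K^*$ of valuation zero. A function on $X$ is {\bf elementary} with centre $\xi\in\RR^g$ if it has the form
\[ v\mapsto t^{|v-\xi|^2}\,\psi(v-v_0)\,f(v-v_0)~. \]
Here $\psi$ is a unit character of $\Lambda_0$, and $f\not\equiv0$ is either affine or of the form $a+b\rho$ with $a,b\in K$ and a unit character $\rho$.

\begin{lemma}\label{lem:loc}
Let $\Phi$ be a sum of at least one and at most four elementary functions on $X$ with distinct centres. Then $\Phi\not\equiv0$, and every point minimising $\val\Phi$ lies within distance $1+C_0\delta$ of one of the centres.
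\end{lemma}

\begin{prf}
Consider one of the functions $f$. In the second form, $\val f$ is constant unless $\val a=\val b$, in which case we normalise this common value to zero. In both forms $\val(f(n)-f(n'))=w(n-n')$, for a function $w$ whose superlevel sets are subgroups. So the nonempty superlevel sets of $\val f$ are cosets. Since subgroups of $\Lambda_0$ are finitely generated, $\val f$ attains a minimum on every coset.

Let $m$ be the minimum on $\Lambda_0$. The set $C=\{\val f>m\}$ is empty or a coset of the proper subgroup $H=\{w>m\}$. For $h\in H$ and $k\ge1$ we have $w(kh)=w(h)$. For affine $f$ this is clear. In the other form, $\rho(h)$ has residue one, so $1+\rho(h)+\cdots+\rho(h)^{k-1}$ has valuation zero. Consequently the subset of $C$ on which $\val f$ exceeds its minimum over $C$ is empty, or a coset of a proper saturated subgroup of $H$. It therefore lies in a hyperplane. Outside this hyperplane $\val f$ takes at most two values, one of which may be $\infty$.

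Now write $\Phi=\sum\Phi_j$, with data $\xi_j,f_j,m_j,C_j$, undoing the normalisations. Let $m_1$ be the least of the $m_j$. For $i\ne j$ the function $|v-\xi_i|^2-|v-\xi_j|^2$ is affine and nonconstant. Hence the finite values among the $\val\Phi_j(v)$ are distinct outside at most $4+6\cdot4=28$ hyperplanes.

By (L3) there is a point $v_1\in X$ outside these hyperplanes and outside $v_0+C_1$, with $|v_1-\xi_1|\le1+C_0\delta$. No cancellation occurs at $v_1$, so $\val\Phi(v_1)\le(1+C_0\delta)^2+m_1$. If $v$ is a minimiser, then for some $j$
\[ |v-\xi_j|^2+m_j\le\val\Phi(v)\le(1+C_0\delta)^2+m_1~, \]
which proves the lemma.
\end{prf}

Assume that $L$ is not very ample, and take the data from Proposition \ref{prop:fail}. Define $x,y\in\RR^g$ by
\[ \val u(n)=-2\langle n,x\rangle~,\qquad\val u'(n)=-2\langle n,y\rangle~, \]
with $y=x$ in case (II).

We next replace approximate coincidences between the centres by exact ones. Consider all pairs $(\ell,\lambda)$ in which $\ell(X,Y)$ is one of the forms $2X$, $2Y$, $X+Y$, $X-Y$, the vector $\lambda\in\Lambda$ has its class in $S+S$ or $S-S$, and $|\ell(x,y)-\lambda|<1/10$. There are $x_0,y_0\in\Lambda_\QQ$ with
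\begin{equation}\label{eq:exact}
\ell(x_0,y_0)=\lambda\qquad\mbox{for all these pairs.}
\end{equation}
Indeed, a minimal linear relation among the forms, repetitions allowed, can be written with integer coefficients whose absolute values sum to at most four. The same combination of the $\lambda$ has length below $4/10$, so it vanishes by (L2). Thus the system (\ref{eq:exact}) is consistent.

In case (II) we have $y_0=x_0$. In case (I), if $x_0-y_0\in\Lambda_0$, we change $u'$ by a period to arrange $y_0=x_0$.

Call $v\in\Lambda_\QQ$ {\bf near} if, for one of the two signs, $n=x_0\pm v$ defines a short vector $n-x$, or $n=y_0\pm v$ defines a short vector $n-y$.

\begin{prop}\label{prop:count}
Let $v_1,\ldots,v_N$ and $v_1',\ldots,v_N'$ be near. Assume $v_i\ne\pm v_j$ for $i\ne j$, and $v_i\ne\pm v_j'$ for all $i,j$. Suppose that
\[ |v_i|^2-|v_i'|^2\in\val(k^*)\qquad(1\le i\le N) \]
for a field $\CC\subset k\subset K$ of transcendence degree $\tau\le2g+1$. Then
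\begin{equation}\label{eq:count}
N\le\tau+O(g^{7/10}\log g)~.
\end{equation}
\end{prop}

\begin{prf}
It suffices to treat $N\le3g$, since the conclusion excludes $N=3g$. To each of the $m\le6g$ distinct pairs $\pm v$ among the given vectors attach one short vector, as in the definition of nearness. It is congruent to $\pm v$ modulo the span $P$ of $x-x_0$ and $y-y_0$.

This family is separated. For suppose that $|a\pm a'|<1/10$. If $a,a'$ have the same centre and the sign is negative, then $a=a'$ by (L2). Otherwise the inequality defines one of the pairs $(\ell,\lambda)$ in (\ref{eq:exact}). In both cases $a$ and $a'$ belong to the same pair $\pm v$.

Let $e_v$ be the standard basis of $\RR^m$, indexed by these pairs. By Proposition \ref{prop:squares}, the linear map $e_v\mapsto v\otimes v$ has a kernel of dimension $O(g^{7/10}\log g)$. The $N$ vectors $e_{v_i}-e_{v_i'}$ are independent. So the rational tensors $v_i\otimes v_i-v_i'\otimes v_i'$ have rank at least $N-O(g^{7/10}\log g)$. By (L1), the numbers $|v_i|^2-|v_i'|^2$ have the same rank over $\QQ$. Abhyankar's inequality bounds this rank by $\tau$.
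\end{prf}

Finally we centre the theta series at $x_0$ and $y_0$. Define characters $p(n)=u(n)t^{2\langle n,x_0\rangle}$ and $p'(n)=u'(n)t^{2\langle n,y_0\rangle}$ of $\Lambda$. After absorbing a power of $t$ into $c$, the equations of Proposition \ref{prop:fail} read
\begin{equation}\label{eq:E}
\sum_{v\in\Lambda_\QQ}t^{|v|^2}E_r(v)=0\qquad(r\in G)~,
\end{equation}
where
\[ E_r(v)=\begin{cases}
({\bf 1}_r\,p)(x_0+v)-c\,({\bf 1}_r\,p')(y_0+v)&\mbox{in case (I),}\\
({\bf 1}_r\,pf)(x_0+v)&\mbox{in case (II).}
\end{cases} \]
Here ${\bf 1}_r$ is the indicator function of $r$, and functions on $\Lambda$ are extended by zero. Let $k$ be the field generated over $\CC$ by $c$ and the values of $p,p'$ in case (I), and by the values of $p,f$ in case (II). Its transcendence degree $\tau$ is at most $2g+1$.

We speak of {\bf symmetric position} if
\begin{equation}\label{eq:sym}
x=x_0~,\quad y=y_0~,\quad2x\in\Lambda~,\quad x-y\in\Lambda~.
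\end{equation}

\begin{prop}\label{prop:rank}
Assume that the position is not symmetric. Then the dimension $N$ of the span of the functions $M_r(v)=E_r(v)+E_r(-v)$, $r\in S$, satisfies (\ref{eq:count}).
\end{prop}

\begin{prf}
Let $\Phi(v)=t^{|v|^2}\sum_{r\in S}a_rM_r(v)$ with $a_r\in K$. In case (I), on each coset of $\Lambda_0$ it is a combination of at most four terms
\begin{equation}\label{eq:four}
t^{|v|^2}p(x_0\pm v)~,\qquad t^{|v|^2}p'(y_0\pm v)~.
\end{equation}
They are elementary, with centres $\pm(x-x_0)$ and $\pm(y-y_0)$. A term occurs only if its argument lies in a class from $S$.

If three terms on one coset had the same centre, all centres would be zero, and comparing the arguments would give (\ref{eq:sym}). So at most two terms share a centre, and their sum is elementary or zero. In case (II) there are at most two terms, and equal centres would again give (\ref{eq:sym}). By Lemma \ref{lem:loc}, if $\Phi\not\equiv0$, every point minimising $\val\Phi$ is near.

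Choose $N$ independent functions $M_r$, and combine them into a column $M(v)\in k^N$. The columns $t^{|v|^2}M(v)$ span $K^N$ and tend to zero. We can therefore choose $N$ of them, at points $v_1,\ldots,v_N$, whose determinant has minimal valuation. Since $M$ is even, $v_i\ne\pm v_j$ for $i\ne j$.

Let $\Phi_i(v)$ be the $i$th coordinate of $t^{|v|^2}M(v)$ in this basis. It is a function of the kind just considered. By Cramer's rule and (\ref{eq:E}),
\[ \val\Phi_i\ge0~,\qquad\Phi_i(\pm v_j)=\delta_{ij}~,\qquad\sum_v\Phi_i(v)=0~. \]
The points $\pm v_1,\ldots,\pm v_N$ contribute $1$ or $2$ to the sum. Hence $\val\Phi_i(v_i')=0$ at some other point $v_i'$. Both $v_i$ and $v_i'$ minimise $\val\Phi_i$, so they are near. Cramer's rule also gives $\Phi_i(v_i')\in t^{|v_i'|^2-|v_i|^2}k^*$. Now Proposition \ref{prop:count} applies.
\end{prf}

\section{Proofs of the main results}\label{sec:proofs}

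Symmetries may reduce the number of independent equations, but they then reduce the number of unknowns as well. We shall reach one of the three situations
\begin{equation}\label{eq:contra}
N\ge2N_0,\ \tau\le2g+1~;\qquad N\ge N_0,\ \tau\le g+1~;\qquad N\ge g/28,\ \tau\le1~.
\end{equation}
For large $g$ each of them contradicts (\ref{eq:count}). In equations between classes, a vector of $\Lambda$ stands for its class.

\medskip\noindent{\bf Proof of Theorem \ref{thm:main}.}
We continue with the assumption that $L$ is not very ample, and with the notation of Section \ref{sec:red}.

{\bf 1. Position not symmetric.} We estimate the number $N$ in Proposition \ref{prop:rank}. In case (II), terms on the same coset have different centres and cannot cancel. So the $M_r$ are independent, and $N=|S|\ge2N_0$ by (S1).

In case (I), after removing the factor $t^{|v|^2}$, the terms (\ref{eq:four}) transform under $\Lambda_0$ by the characters $p^{\pm1}$ and $p'^{\pm1}$. Distinct characters are linearly independent. Call $p$ {\em special} if $2x_0\in\Lambda$ and $p^2=1$ on $\Lambda_0$, and similarly for $p'$ and $y_0$. Call $p,p'$ {\em related} if, for some $\epsilon=\pm1$,
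\[ x_0-\epsilon y_0\in\Lambda\qquad\mbox{and}\qquad p'=p^{\epsilon}\mbox{ on }\Lambda_0~. \]
The two $p$-terms can have the same coset and character only if $p$ is special. A $p$-term and a $p'$-term can do so only if $p,p'$ are related.

Suppose that $p,p'$ are not related. In a relation $\sum a_rM_r=0$ the $p$-terms and the $p'$-terms then cancel separately. If one of $p,p'$ is not special, all $a_r$ vanish, and $N=|S|\ge2N_0$. If both are special, their values are roots of unity, so $\tau\le1$. By (S1) there is a set $S'\subset S$ of at least $N_0$ classes with $r+r'\ne2x_0$ for all $r,r'\in S'$. The $p$-terms of the $M_r$, $r\in S'$, have disjoint supports. Thus $N\ge N_0$.

Suppose that $p,p'$ are related. Then $\tau\le g+1$. Moreover $p$ is not special, since otherwise (\ref{eq:sym}) would hold. Define a permutation of $G$ by $\pi(r)=y_0+\epsilon(r-x_0)$. Let $\sum a_rM_r=0$, with $a_r=0$ outside $S$. The terms with character $p$ on the coset $r-x_0$ give
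\[ a_r=c_r\,a_{\pi(r)} \]
with fixed $c_r\in K^*$. So $(a_r)$ is supported on the cycles of $\pi$ contained in $S$, and on each cycle it is determined by one value. It follows that
\[ N\ge\tfrac12\,|\{r\in S:\pi(r)\ne r\}|~. \]
By (S1) this gives $N\ge N_0$, unless $\epsilon=1$ and $x_0-y_0\in\Lambda_0$. In that remaining case $x_0=y_0$, and $\rho=p'/p=u'/u$ is a nontrivial character of $G$. We have $c_r=c\rho(r)$, so $(a_r)$ is supported in a fixed coset of $\ker\rho$. Now (S2) gives $N\ge N_0$.

In every case we have reached (\ref{eq:contra}).

{\bf 2. Symmetric position with $x=y$.} Here $p$ is a unit character, and (\ref{eq:E}) becomes
\[ \sum_{v\in r-x}t^{|v|^2}(pf)(x+v)=0~. \]
In case (II), $f$ is affine. In case (I), $f=1-c\rho$ with the nontrivial unit character $\rho=p'/p$. The values of $f$ generate a field $k'$ of transcendence degree at most $g+1$ over $\CC$.

Let $S'\subset S$ be a largest set of classes such that $f$ does not vanish identically on any of them, and $r+r'\ne2x$ for all $r,r'\in S'$. For $r\in S'$ the sum has two terms of minimal valuation, at points $v_r\ne v_r'$. They are near by Lemma \ref{lem:loc}, and $|v_r|^2-|v_r'|^2\in\val(k'^*)$. By the choice of $S'$, all these points are distinct up to sign. Thus Proposition \ref{prop:count} applies to $k'$, with $N=|S'|$.

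If $f$ vanishes identically on no class, then $|S'|\ge N_0$ by (S1). Otherwise we are in case (I), $\rho$ is a character of $G$, and $c$ is a root of unity. Then $k'=\CC$, and the classes on which $f$ vanishes form a coset of $\ker\rho$. By (S2), $|S'|\ge g/8$. Both alternatives appear in (\ref{eq:contra}).

{\bf 3. Symmetric position with $x\ne y$.} We are in case (I), and $x-y\notin\Lambda_0$. Both $p$ and $p'$ are unit characters. The terms of (\ref{eq:E}) are indexed by the disjoint cosets $r-x$ and $r-y$, on which they have valuations $|v|^2$ and $|v|^2+\val c$ respectively.

For $r\in S$, choose two terms of minimal valuation, at points $v_r\ne v_r'$. They are near by (L3). The equality $v_r'=-v_r$ requires
\[ 2r\in Y:=\{2x,\,2y,\,x+y\}\subset G~. \]

If $Y$ does not contain $2G$, then by (S3) at least $g/4$ classes of $S$ have $2r\notin Y$. A given pair $\pm v$ occurs in at most four of the equations. So we can retain at least $g/28$ of these classes in such a way that all the $v_r,v_r'$ are distinct up to sign. Proposition \ref{prop:count} applies to the field $\CC(c)$, and we reach (\ref{eq:contra}).

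If $Y$ contains $2G$, then $Y=2G$ has order three. By (S4) the set $S'=\{r\in S:2r=2x\}$ has at least $N_0$ elements. For $r\in S'$ the coset $r-x$ is invariant under $v\mapsto-v$, so that
\[ \sum_{v\in r-x}t^{|v|^2}\,\frac{p(x+v)+p(x-v)}2~-~c\sum_{v\in r-y}t^{|v|^2}p'(y+v)=0~. \]
The summand of the first sum is even, and it is elementary or zero. Doubling maps $r-x$ into $\Lambda_0$, and $r-y$ into the class $2x-2y$, which has order three. Hence the cosets $r-x$, $r-y$ and $y-r$, for $r\in S'$, are all distinct.

Equal terms at $v$ and $-v$ do not cancel. So the minimal valuation in the displayed equation is attained at two points with $v_r\ne\pm v_r'$. They are near by Lemma \ref{lem:loc}, and points belonging to different classes are distinct up to sign. As $p'$ is a unit character, $|v_r|^2-|v_r'|^2$ lies in the value group of the field generated over $\CC$ by $c$ and the values of $p$. This field has transcendence degree at most $g+1$, and once more we reach (\ref{eq:contra}).

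Hence $L$ is very ample, and so is the type $D$. \hfill$\Box$

\medskip\noindent{\bf Proof of Proposition \ref{prop:nec}.}
Up to translation of $L$, every complex pair $(A,L)$ of type $D$ is given by $A=\CC^g/(\ZZ^g+\Omega D\ZZ^g)$ and the basis
\[ \theta_r(z)=\sum_{n\in r}\exp(\pi i\,n^T\Omega n+2\pi i\,n^Tz)~,\qquad r\in\ZZ^g/D\ZZ^g~. \]
Here $\Omega$ lies in the Siegel half space, and $D$ is read as a diagonal matrix. Since $\theta_r(-z)=\theta_{-r}(z)$, the odd sections form a space of dimension $\nu$.

For (i) we use the argument of Iyer \cite{Iy1}. Suppose that $L$ is very ample, and let $Z$ be the common zero scheme of the odd sections. The involution $-1$ acts trivially on the linear subspace which they cut out. Hence $Z$ lies in the fixed scheme of $-1$ on $A$, which consists of $4^g$ reduced points. If $\nu<g$, then $Z$ has positive dimension, a contradiction. If $\nu=g\ge5$, then $Z$ has length $g!\,\chi\ge g!\,(2g+1)>4^g$, again a contradiction.

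In (ii), the case $a=0$ is covered by Ohbuchi's theorem. For $a\ge1$ we use the classical vanishing of even theta functions at odd half periods; compare \cite{NR}. Let $e_1,\ldots,e_g$ be the standard basis, and put $z=(e_1-\Omega e_1)/2$. The term of index $n$ in $\theta_r(z)$ is
\[ (-1)^{n_1}\exp\big(\pi i\,n^T\Omega(n-e_1)\big)~. \]
If $2r=0$, the involution $n\mapsto e_1-n$ preserves $r$, because $d_1=1$. It changes the sign of this term, so $\theta_r(z)=0$. If $2r\ne0$, then $n_g$ is odd on $r$, and translation by $e_g/2$ changes the sign of $\theta_r$. Thus $\theta_r(z+e_g/2)=-\theta_r(z)$ for all $r$, and $L$ does not separate $z$ from $z+e_g/2$. \hfill$\Box$

\medskip\noindent{\bf Proof of Corollary \ref{cor:lin}.}
The types with $|2G|\le2$ are settled by Proposition \ref{prop:nec}. For the others, $2^\sigma=\chi/|2G|\le\chi/3$, so $\nu\ge\chi/3$. Theorem \ref{thm:main} gives the statement for any fixed $C>3$ and large $g$. For the finitely many remaining $g$, enlarge $C$ so that $Cg>2^{2g-1}$, and apply Ito's theorem quoted in the introduction. The failure for $C=3$ is shown in the next section. \hfill$\Box$

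\section{Two concrete families}

{\bf 1. Exponent three.} For $D=(1^{g-s},3^s)$ we have $\nu=(3^s-1)/2$. The theorem of Lefschetz covers $g=s$, and for $s\ge3$ the condition $\chi>2^{2g-1}$ is never satisfied. For large $s$, Theorem \ref{thm:main} gives very ampleness throughout the range
\[ s\le g\le\nu-\nu^{3/4}~, \]
while Proposition \ref{prop:nec} excludes it for $g\ge\nu$.

\medskip\noindent{\bf 2. Many even entries.} For $D=(1^{g-s},2^{s-1},6)$ we have $\chi=3\cdot2^s$ and $\nu=2^s$. For large $s$ this type is very ample if $s\le g\le2^s-2^{3s/4}$. It is not very ample for $g=2^s$, where $\chi=3g$. If the last entry $6$ is replaced by $4$, very ampleness is lost for every $g>s$.

\begin{appendix}
\section{A sample of classes}

A bound on $|S|$ was needed in Proposition \ref{prop:lattice}. For large groups $G$ we therefore use only a sample of the theta equations.

\begin{lemma}\label{lem:S}
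Assume that $g$ is large, $\nu\ge N_0$ and $|2G|\ge3$. There is a set $S\subset G$ with $|S|\le g^6$ such that the following hold for all $\gamma\in G$.
\begin{enumerate}
\item[(S1)] At least $2N_0$ elements $r\in S$ satisfy $2r\ne\gamma$.
\item[(S2)] For every coset $C$ of a proper subgroup, $S\setminus C$ has at least $N_0$ elements. At least $g/4$ of them satisfy $2r\ne\gamma$.
\item[(S3)] If $Y\subset G$ has at most three elements and does not contain $2G$, then at least $g/4$ elements $r\in S$ satisfy $2r\notin Y$.
\item[(S4)] If $|2G|=3$ and $\gamma\in2G$, then at least $N_0$ elements $r\in S$ satisfy $2r=\gamma$.
\end{enumerate}
\end{lemma}

\begin{prf}
The nonempty fibres of $r\mapsto2r$ are cosets with $2^\sigma=\chi/|2G|$ elements. For $S=G$, the five numbers in question are thus at least $2\nu$, $\chi/2$, $\chi/6$, $\chi/4$ and $\nu$. Since $\chi\ge2\nu$, this settles the case $\chi\le g^6$.

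If $\chi>g^6$, let $S$ consist of $g^2$ independent uniform elements of $G$. They are distinct with probability $1-o(1)$. We claim that, with probability $1-o(1)$, every coset $C$ of every subgroup satisfies
\[ |S\cap C|\le\Big(\frac{|C|}{\chi}+\frac1{100}\Big)g^2~. \]
As a quotient of $\ZZ^g$, the group $G$ has at most $m^g$ subgroups of index $m$, hence at most $m^{g+1}$ cosets of index $m$. For each of them the probability of failure is at most $e^{-g^2/5000}$, by Hoeffding's inequality. It is also at most $2^{g^2}m^{-g^2/100}$. Using the first bound for $m\le2^{200}$ and the second for larger $m$, we find that the total is $o(1)$.

Each set in (S1)--(S4) arises from $S$ by removing at most three cosets, whose densities in $G$ sum to at most $5/6$. It therefore has at least $g^2/10$ elements, which suffices.
\end{prf}
\end{appendix}

\end{document}
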